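\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calF}{\mathcal{F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\erf}{erf}

\begin{document}

\title[Riesz transforms of L\'evy processes]{First order Riesz transforms of L\'evy processes and the Riesz--Titchmarsh problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the first order Riesz transform along a jump of a symmetric L\'evy process on a Lie group is bounded on $L^p$, $1<p<\infty$, with the Pichorides constant $\cot(\pi/2p^*)$, provided that the law of the process is invariant under conjugation by that jump. On $\Z^d$ this is the exact norm in every dimension. The case $d=1$ says that the Riesz--Titchmarsh transform and the Hilbert transform have the same norm, as Titchmarsh asserted in 1926. This was known when $p$ or its conjugate is an even integer. The proof uses a new martingale transform inequality, which we derive from a sharp form of Matsaev's inequality for nilpotent matrices. We also prove Laeng's conjecture on shifted discrete Hilbert transforms and find the best constants in the Plancherel--P\'olya and Marcinkiewicz--Zygmund sampling inequalities.
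\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two constants dominate the probabilistic theory of singular integrals. The first is Burkholder's $p^*-1$, the norm of martingale transforms \cite{Bur}. It controls operators of second order, and it does so whether or not the underlying process has jumps. This was shown for L\'evy processes on $\R^n$ in \cite{BanBog,BanBieBog}, and for L\'evy processes on arbitrary Lie groups by Applebaum and Ba\~nuelos \cite{AppBan}. For lattices see \cite{DomPet}, and for the recent identification of $p^*-1$ with the norm of the Beurling--Ahlfors operator see \cite{Iwa}. The second is the smaller constant
\[
B_p=\cot\Big(\frac{\pi}{2p^*}\Big),
\]
which Pichorides \cite{Pic} found to be the norm of the Hilbert transform. It controls the first order Riesz transforms on $\R^n$ \cite{IwaMar,BanWan} and on compact Lie groups \cite{Arc}. The martingale proofs of these first order bounds need orthogonal martingales with continuous paths, and they break down in the presence of jumps.

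The difficulty is already present for the simple random walk on $\Z$. Up to sign, its Riesz transform $\nabla(-\Delta)^{-1/2}$ is the case $\alpha=1/2$ of
\begin{equation}\label{Talpha}
T_\alpha a(n)=\frac{\sin\pi\alpha}{\pi}\sum_{m\in\Z}\frac{a(m)}{n-m+\alpha},\qquad 0<\alpha<1 .
\end{equation}
M.~Riesz \cite{Rie} and Titchmarsh \cite{Tit} proved that $T_{1/2}$ is bounded on $\ell^p$. Titchmarsh also asserted that it has the same norm as the Hilbert transform $H$, but withdrew the argument in the following year. Laeng \cite{Lae} conjectured more generally that $T_\alpha$ has the norm of $\cos(\pi\alpha)I+\sin(\pi\alpha)H$. Ba\~nuelos and Kwa\'snicki \cite{BanKwa1} obtained the norm $B_p$ for Hilbert's operator with kernel $1/(\pi n)$, which is an average of translates of $T_{1/2}$. For $T_{1/2}$ itself they obtained it when $p$ or its conjugate is an even integer \cite{BanKwa2}, and we know of no result for other exponents. For the Riesz transforms of the simple random walk on $\Z^d$, dimension-free bounds that do not identify the norm are given in \cite{Lus,JMP,DIPV}.

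This paper supplies the missing first order theory. Suppose that a symmetric L\'evy process on a Lie group $G$, with generator $\calL$, jumps by $y$ and by $y^{-1}$ at rate $c$, and that its law is invariant under conjugation by $y$. With $\nabla_yf(\sigma)=f(\sigma y)-f(\sigma)$, we prove that
\begin{equation}\label{main}
\big\|\sqrt c\,\nabla_y(-\calL)^{-1/2}f\big\|_p\le B_p\|f\|_p,\qquad 1<p<\infty .
\end{equation}
The invariance is automatic on abelian groups. On $\Z^d$ the constant is attained for all $d$ and $p$, and $d=1$ is Titchmarsh's assertion. The method also yields Laeng's conjecture and the exact equivalence constants between the $L^p$ norm of a band-limited function and the $\ell^p$ norm of its samples. We do not treat jumps for which the invariance fails, nor the full vector of Riesz transforms.

The proof passes through matrices. Matsaev \cite{Mat} showed that the imaginary part of a Volterra operator is dominated by its real part in the Schatten norms, and Gohberg and Krein \cite{GohKre} found the best constant $B_p$ for $p=2^k$. The use of determinants in that problem, and its link with discrete Hilbert transforms through Volterra convolution operators, belong to this classical work. Our essential outside tool is Hein\"avaara's tracial joint spectral measure \cite{Hei}. We show that for a nilpotent matrix it behaves like a Jensen measure for the origin, so that the subharmonic method of Pichorides and Cole (see \cite{Gam}) applies to it. Riesz transforms are then written as averages of triangular truncations with respect to random orders. Gaussian averaging of Hilbert transforms goes back to Pisier \cite{Pis}, and non-commutative methods for discrete Riesz transforms are due to Lust-Piquard \cite{Lus} and Junge, Mei and Parcet \cite{JMP}. What matters in the averages used here is that nothing is lost in the constant.

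The results we quote are collected in \S2. In \S3 we transfer sharp inequalities from analytic functions to nilpotent matrices (Theorem \ref{transfer}) and deduce a criterion for Fourier multipliers. In \S4 we prove the martingale inequality (Theorem \ref{mart}) and project it onto the group, as in \cite{AppBan}, to obtain \eqref{main} (Theorem \ref{riesz}). In \S5 we compute the multipliers on lattices, on compact groups and on $\R^n$, and we give a companion bound for non-symmetric laws. In \S6 we return to the integers and prove Laeng's conjecture and the sampling inequalities (Corollaries \ref{laeng} and \ref{sampling}).

\vspace{5pt}

{\bf Notation.} Throughout, $1<p<\infty$, $q=p/(p-1)$ and $p^*=\max\{p,q\}$. The unit circle $\T$ carries normalized arc length. For a square matrix $X$ we write $\|X\|$ for the operator norm, $\|X\|_p=(\tr(X^*X)^{p/2})^{1/p}$, $\Re X=(X+X^*)/2$ and $\Im X=(X-X^*)/2i$. If $z$ is a complex number, a complex function or a square matrix, and $\theta\in[0,\pi]$, then
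\[
z_\theta=\Re(e^{-i\theta}z)=\cos\theta\,\Re z+\sin\theta\,\Im z .
\]
We put $\sgn0=0$ and $\erf x=2\pi^{-1/2}\int_0^xe^{-u^2}du$. The symbol of a translation invariant operator on an abelian group is the factor by which it multiplies each character.

\section{Preliminaries}

\subsection{Sharp inequalities for conjugate functions}
Let $\mathcal P_0$ be the set of complex polynomials $F$ with $F(0)=0$, with norms taken on $\T$. For $F\in\mathcal P_0$, Pichorides' inequality \cite{Pic} reads
\begin{equation}\label{pich}
\|\Im F\|_p\le B_p\|\Re F\|_p .
\end{equation}
Hollenbeck, Kalton and Verbitsky \cite{HKV} (see also \cite{DGZ}) proved that
\begin{equation}\label{hkv}
\|F_\theta\|_p\le B_p(\theta)\|\Re F\|_p ,
\end{equation}
where
\[
B_p(\theta)^p=\max_{s\in\R}
\frac{|\cos(s-\theta+\frac{\pi}{2p})|^p+|\cos(s-\theta-\frac{\pi}{2p})|^p}
{|\cos(s+\frac{\pi}{2p})|^p+|\cos(s-\frac{\pi}{2p})|^p}.
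\]
They also showed that $B_p(\theta)$ is the norm of $\cos\theta\,I+\sin\theta\,H$ on $L^p(\R)$. In particular $B_p(\pi/2)=B_p$. Finally, Verbitsky \cite{Ver} (see also \cite{Ess}) proved that
\begin{equation}\label{verb}
\sin\Big(\frac{\pi}{2p^*}\Big)\|F\|_p\le\|\Re F\|_p\le\cos\Big(\frac{\pi}{2p^*}\Big)\|F\|_p .
\end{equation}

All these constants are best possible in $\mathcal P_0$. Indeed, for $0<\gamma<1/p$ the function $F(z)=e^{is}\{((1+z)/(1-z))^\gamma-1\}$ is an $H^p$ limit of elements of $\mathcal P_0$. As $\gamma\uparrow1/p$ its norm tends to infinity, and $\|F_\theta\|_p^p/\|F\|_p^p$ tends to the mean of the two numbers $|\cos(s-\theta\pm\frac\pi{2p})|^p$. For \eqref{verb} take $s=0$ and $s=\pi/2$.

Inequalities of this kind always come from subharmonic minorants, by the following theorem of Poletsky \cite{Pol} and Bu and Schachermayer \cite{BuSch}.

\begin{theorem}\label{envelope}
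If $\Phi:\C\to\R$ is continuous, then
\[
\Phi_*(z)=\inf\Big\{\int_\T\Phi(z+F):F\in\mathcal P_0\Big\}
\]
is either subharmonic on $\C$ or identically $-\infty$.
\end{theorem}

\subsection{Tracial joint spectral measures}
We state the main theorem of \cite{Hei} for the Hermitian pair $(\Re T,\Im T)$, identifying $\R^2$ with $\C$.

\begin{theorem}[Hein\"avaara]\label{tjsm}
For every $n\times n$ complex matrix $T$ there is a positive Borel measure $\mu_T$ on $\C\setminus\{0\}$ with the following property. Let $h:\R\to\R$ be a Borel function such that $h(0)=0$ and $h(x)/x$ is locally integrable, and let $\lambda_1(\theta),\dots,\lambda_n(\theta)$ be the eigenvalues of $T_\theta$. Then for every $\theta$,
\begin{equation}\label{hei}
\int h(z_\theta)\,\mu_T(dz)=\sum_{j=1}^n\int_0^1h(s\lambda_j(\theta))\,\frac{1-s}{s}\,ds .
\end{equation}
\end{theorem}

We need three consequences. The choice $h(x)=|x|^r$, $r>0$, gives
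\begin{equation}\label{moments}
\|T_\theta\|_r^r=r(r+1)\int|z_\theta|^r\mu_T(dz),
\end{equation}
so that $\int|z|\,\mu_T(dz)<\infty$. Taking for $h$ the indicator of $\{|x|>\|T\|\}$ shows that $\mu_T$ is carried by the disc $|z|\le\|T\|$. Taking $h(x)=x^k$ and comparing the coefficients of $e^{-ik\theta}$ gives
\begin{equation}\label{holo}
k(k+1)\int z^k\mu_T(dz)=\tr T^k,\qquad k\ge1 .
\end{equation}

\subsection{L\'evy processes and their Riesz transforms}\label{levy}
Let $G$ be a second countable Lie group with a right Haar measure $d\sigma$. We do not assume $G$ connected, so countable discrete groups are included. Let $\phi$ be a L\'evy process on $G$, that is, a stochastically continuous process starting at the identity whose increments $\phi(s)^{-1}\phi(t)$ are stationary and independent. Its semigroup is $P_tf(\sigma)=\E f(\sigma\phi(t))$, and we call the generator $\calL_0$.

Fix $y\in G$ and $c>0$. We assume that for all $t\geq 0$,
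\begin{equation}\label{hyp}
\phi(t),\quad\phi(t)^{-1}\quad\text{and}\quad y\phi(t)y^{-1}\quad\text{have the same law.}
\end{equation}
With $Uf(\sigma)=f(\sigma y)$, this says that $P_t$ is self-adjoint on $L^2(G)$ and commutes with $U$. Put
\[
\nabla_y=U-I,\qquad\Delta_y=U+U^{-1}-2I,\qquad\calL=\calL_0+c\Delta_y .
\]
Then $\calL$ generates the L\'evy process obtained from $\phi$ by adding $c(\delta_y+\delta_{y^{-1}})$ to its L\'evy measure. This is the precise setting of \eqref{main}. Since $-\calL\ge c\nabla_y^*\nabla_y$, the \emph{Riesz transform}
\[
R_y=\sqrt c\,\nabla_y(-\calL)^{-1/2},
\]
defined to be zero on the kernel of $\calL$, is a contraction on $L^2(G)$. By the spectral theorem,
\begin{equation}\label{subord}
\sqrt{\frac c\pi}\int_0^{t}\nabla_y\,e^{cu\Delta_y}P_u\,\frac{du}{\sqrt u}
=R_y\erf\big(\sqrt{-t\calL}\big)\longrightarrow R_y
\end{equation}
strongly on $L^2(G)$ as $t\to\infty$.

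\section{Nilpotent matrices and random orders}

In this section we show that homogeneous inequalities for $\mathcal P_0$ hold for nilpotent matrices with the same constants. Let $T$ be a nilpotent $n\times n$ matrix and let $\mu=\mu_T$.

\begin{prop}\label{potential}
For every $w\neq0$,
\[
\int\log\Big|1-\frac{z^2}{w^2}\Big|\,\mu(dz)\ge0 .
\]
\end{prop}

\begin{proof}
If $M$ is an invertible matrix, then $|\det M_\theta|=|\det\frac12(M+e^{2i\theta}M^*)|$. Jensen's formula for the polynomial $\zeta\mapsto\det\frac12(M+\zeta M^*)$ gives
\begin{equation}\label{jensen}
\frac1\pi\int_0^\pi\log|\det M_\theta|\,d\theta\ge\log|\det(M/2)| ,
\end{equation}
with equality when $M$ is a scalar. Let $h(x)=\log|1-x^2|$. The scalar case, applied to $w-z$, $w+z$ and $w$, gives
\[
\log\Big|1-\frac{z^2}{w^2}\Big|=\frac1\pi\int_0^\pi h\Big(\frac{z_\theta}{w_\theta}\Big)\,d\theta .
\]
For $w_\theta\ne0$, formula \eqref{hei} shows that $z_\theta\neq\pm w_\theta$ for $\mu$-almost every $z$, and that
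\[
\int\Big|h\Big(\frac{z_\theta}{w_\theta}\Big)\Big|\,\mu(dz)
\le n\int_0^{\|T\|/|w_\theta|}|h(x)|\,\frac{dx}{x}\le C_T\big(1+\log^2|w_\theta|\big).
\]
The right side is integrable in $\theta$. We may therefore use Fubini's theorem on both sides of \eqref{hei}, and the integral in the statement equals
\[
\int_0^1\bigg\{\frac1\pi\int_0^\pi
\log\frac{|\det(wI-sT)_\theta|\,|\det(wI+sT)_\theta|}{|w_\theta|^{2n}}\,d\theta\bigg\}\frac{1-s}{s}\,ds .
\]
Since $T$ is nilpotent, $\det(wI\pm sT)=w^n$. By \eqref{jensen} the expression in braces is at least $2\log|(w/2)^n|-2n\log|w/2|=0$.
\end{proof}

\begin{prop}\label{subharmonic}
Let $V$ be subharmonic on $\C$, with $V(0)=0$ and $V(rz)=|r|^pV(z)$ for all real $r\ne0$. Then $V$ is $\mu$-integrable and $\int V\,d\mu\ge0$.
\end{prop}

\begin{proof}
The Riesz measure $\varrho$ of $V$ is even and homogeneous of degree $p$. It therefore has no atom at the origin, and in polar coordinates it is $r^{p-1}dr\,d\eta$ for a finite positive measure $\eta$ on $\T$. Fix $R>\|T\|$. Since $\log|w|$ is $\varrho$-integrable on $|w|<R$, the Riesz decomposition can be written as
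\[
V(z)=\frac12\int_{|w|<R}\log\Big|1-\frac{z^2}{w^2}\Big|\,\varrho(dw)+\Re\sum_{k\ge1}c_kz^k,\qquad|z|<R .
\]
The constant term vanishes because $V(0)=0$. The series may be integrated term by term against $\mu$, since $\mu$ lives on $|z|\le\|T\|$ and integrates $|z|$. Its integral is zero by \eqref{holo}. For the first term we have
\[
\int_{|w|<R}\bigg|\log\Big|1-\frac{z^2}{w^2}\Big|\bigg|\,\varrho(dw)
\le R^{p-1}\eta(\T)\,|z|\,\sup_{\zeta\in\T}\int_0^\infty\Big|\log\Big|1-\frac{\zeta}{r^2}\Big|\Big|\,dr\le C|z| .
\]
So Fubini's theorem applies, and Proposition \ref{potential} finishes the proof.
\end{proof}

Now let $\kappa$ be a finite real signed measure on $[0,\pi]$ such that
\begin{equation}\label{condA}
\int\|F_\theta\|_p^p\,\kappa(d\theta)\ge0\qquad\text{for all }F\in\mathcal P_0 .
\end{equation}
Put $\Phi(z)=\int|z_\theta|^p\kappa(d\theta)$, and let $\Phi_*$ be as in Theorem \ref{envelope}. Taking $F=0$ shows that $\Phi_*\le\Phi$, and then \eqref{condA} says that $\Phi_*(0)=0$. Hence $\Phi_*$ is subharmonic. Replacing $F$ by $rF$ shows that $\Phi_*(rz)=|r|^p\Phi_*(z)$. By \eqref{moments} and Proposition \ref{subharmonic},
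\[
\int\|T_\theta\|_p^p\,\kappa(d\theta)=p(p+1)\int\Phi\,d\mu\ge p(p+1)\int\Phi_*\,d\mu\ge0 .
\]
Inequality \eqref{pich} is \eqref{condA} for $\kappa=B_p^p\delta_0-\delta_{\pi/2}$. We have proved the following.

\begin{theorem}\label{transfer}
If $\kappa$ satisfies \eqref{condA}, then
\begin{equation}\label{condB}
\int\|T_\theta\|_p^p\,\kappa(d\theta)\ge0\qquad\text{for all nilpotent matrices }T .
\end{equation}
In particular, every nilpotent matrix satisfies
\begin{equation}\label{matsaev}
\|\Im T\|_p\le B_p\|\Re T\|_p .
\end{equation}
\end{theorem}

We use \eqref{matsaev} through the next two propositions.

\begin{prop}\label{schur}
For all real numbers $\alpha_1,\dots,\alpha_n$ and every $n\times n$ complex matrix $X$,
\[
\big\|\big(X_{jk}\sgn\sin(\alpha_j-\alpha_k)\big)_{j,k}\big\|_p\le B_p\|X\|_p .
\]
\end{prop}

\begin{proof}
Write $\alpha_j=\tau_j+\pi n_j$ with $\tau_j\in[0,\pi)$ and $n_j\in\Z$. Then
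\[
\sgn\sin(\alpha_j-\alpha_k)=(-1)^{n_j}(-1)^{n_k}\sgn(\tau_j-\tau_k).
\]
Diagonal unitary factors do not change Schatten norms, so it suffices to bound $SX=(X_{jk}\sgn(\tau_j-\tau_k))$.

Suppose first that $X$ is Hermitian with zero diagonal and that the $\tau_j$ are distinct. Let $T_{jk}=2X_{jk}$ if $\tau_j>\tau_k$, and $T_{jk}=0$ otherwise. Then $T$ is nilpotent, $\Re T=X$ and $\Im T=-iSX$, so \eqref{matsaev} gives the bound. If some of the $\tau_j$ coincide, break the ties in two opposite ways and average.

For general $X$, apply this to the Hermitian matrix $\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$, using the list $\tau_1,\dots,\tau_n$ twice. This matrix has norm $2^{1/p}\|X\|_p$. Its transform has norm $2^{1/p}\|SX\|_p$, because $S(X^*)=-(SX)^*$.
\end{proof}

\begin{prop}\label{criterion}
Let $A$ be a finite abelian group, and let $m$ be the symbol of a convolution operator on $\Z^d\times A$ with summable kernel. Suppose that for any distinct characters $\xi_1,\dots,\xi_n$ there are real random variables $\alpha_j$ and unimodular constants $\beta_j,\beta_j'$ such that
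\[
m(\xi_j-\xi_k)=\beta_j\beta_k'\,\E\sgn\sin(\alpha_j-\alpha_k),\qquad1\le j,k\le n .
\]
Then the operator has norm at most $B_p$ on $\ell^p(\Z^d\times A)$.
\end{prop}

\begin{proof}
Periodize the kernel to the finite group $\Z_L^d\times A$, and let $\xi_1,\dots,\xi_n$ be all the characters of that group. If $f=\sum_j\hat f(\xi_j)\xi_j$, then $X=(\hat f(\xi_j-\xi_k))$ is the matrix of multiplication by $f$ in the orthonormal basis of normalized characters. Hence $\|X\|_p=\|f\|_{\ell^p}$. Applying the periodized operator to $f$ multiplies the entry $X_{jk}$ by $m(\xi_j-\xi_k)$. By Proposition \ref{schur} and the triangle inequality, the periodized operator has norm at most $B_p$. Apply this to the periodization of a finitely supported function and let $L\to\infty$.
\end{proof}

\section{A martingale transform and its projection}

\subsection{Transforms by truncated Riesz kernels}
On $\Z$ write $\nabla a(j)=a(j+1)-a(j)$ and $\Delta=-\nabla^*\nabla$. For $t>0$ define
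\[
K_t=\frac1{\sqrt\pi}\int_0^t\nabla e^{u\Delta}\,\frac{du}{\sqrt u} .
\]
Then $K_ta(j)=\sum_kb_t(k)a(j+k)$ with $b_t\in\ell^1(\Z)$. At the character $j\mapsto e^{ijx}$ the symbol of $K_t$ is
\begin{equation}\label{symbol}
m_t(x)=ie^{ix/2}\erf\big(2\sqrt t\,\sin(x/2)\big),\qquad x\in\R .
\end{equation}

The error function can be expressed through windings. Let $Z$ be a standard planar Brownian motion started at $1$, and put
\[
h(t)=\int_0^{1/(8t)}\frac{du}{|Z_u|^2} .
\]
Almost surely $h$ is finite, positive and decreasing.

\begin{prop}\label{winding}
If $\gamma$ is a standard normal variable independent of $h(t)$, then
\[
\erf\big(2\sqrt t\,\sin(x/2)\big)=\E\sgn\sin\big(x/2+\sqrt{h(t)}\,\gamma\big).
\]
\end{prop}

\begin{proof}
Let $u=1/(8t)$. The variable $\Im(e^{ix/2}Z_u)$ is normal with mean $\sin(x/2)$ and variance $u$, so the expectation of its sign is the left side. That sign is also $\sgn\sin(x/2+\arg Z_u)$. By the skew-product representation \cite[Ch.~V, \S2]{RevYor}, the continuous argument $\arg Z_u$ is a real Brownian motion, independent of $|Z|$, evaluated at time $h(t)$.
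\end{proof}

The monotonicity of $h$ allows a different truncation to be applied to each difference of a martingale.

\begin{theorem}\label{mart}
Let $(f_n)_{n=0}^N$ be a martingale in $L^p(\Omega;\ell^p(\Z))$, with differences $d_0=f_0$ and $d_n=f_n-f_{n-1}$. If $t_0\ge t_1\ge\dots\ge t_N>0$ are constants, then
\[
\E\Big\|\sum_{n=0}^NK_{t_n}d_n\Big\|_{\ell^p}^p\le B_p^p\,\E\|f_N\|_{\ell^p}^p .
\]
\end{theorem}

\begin{proof}
Approximating each $f_n$ by simple functions, we may assume that the $\sigma$-algebras $\calF_n$ of the filtration are finite. Conditioning on an atom, we may assume that $\calF_0$ is trivial. For fixed terminal values both sides are continuous in the transition probabilities, so we may take these to be multiples of $1/J$ for an integer $J$. Thus it suffices to treat $\Omega=\Z_J^N$ with the uniform measure, where $\calF_n$ is generated by the first $n$ coordinates.

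For a character $\eta=(\eta_1,\dots,\eta_N)$ of $\Omega$, let $n(\eta)$ be the largest $l$ with $\eta_l\ne0$, and let $n(0)=0$. The difference $d_n$ is the part of the Fourier expansion of $f_N$ with $n(\eta)=n$. So $f_N\mapsto\sum_nK_{t_n}d_n$ is a convolution operator on $\Z\times\Z_J^N$ with summable kernel and with symbol
\[
m(x,\eta)=m_{t_{n(\eta)}}(x).
\]

We verify the hypothesis of Proposition \ref{criterion}. Let $(x_j,\eta^j)$ be finitely many distinct characters, with $x_j\in[0,2\pi)$. Put $h_n=h(t_n)$, so that $h_0\le h_1\le\dots\le h_N$. Take standard normal variables $\gamma_j$, one for each index $j$, and $\gamma(l;\eta_l,\dots,\eta_N)$, one for each $1\le l\le N$ and each string $(\eta_l,\dots,\eta_N)$. All of them are to be independent of each other and of $Z$. Set
\[
\alpha_j=\frac{x_j}2+\sqrt{\frac{h_0}2}\,\gamma_j
+\sum_{l=1}^N\sqrt{\frac{h_l-h_{l-1}}2}\;\gamma(l;\eta^j_l,\dots,\eta^j_N).
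\]
Let $j\ne k$ and $n=n(\eta^j-\eta^k)$. In $\alpha_j-\alpha_k$ the terms with $l>n$ cancel, and all the remaining normal variables are distinct. Given $Z$, this difference is therefore normal with mean $(x_j-x_k)/2$ and variance
\[
h_0+\sum_{l=1}^n(h_l-h_{l-1})=h_n .
\]
By \eqref{symbol} and Proposition \ref{winding},
\[
m(x_j-x_k,\eta^j-\eta^k)=ie^{ix_j/2}\,e^{-ix_k/2}\,\E\sgn\sin(\alpha_j-\alpha_k).
\]
For $j=k$ both sides vanish. Proposition \ref{criterion} now gives the result.
\end{proof}

\subsection{Projection onto the group}
We return to the setting of \S\ref{levy} and estimate $R_y$. Write $\langle f,g\rangle=\int_Gfg\,d\sigma$, and put
\[
K_t^y=\sum_kb_{ct}(k)U^k=\sqrt{\frac c\pi}\int_0^t\nabla_y\,e^{cu\Delta_y}\,\frac{du}{\sqrt u}.
\]
Fix $t_0>t_1>\dots>t_N>0$. For $f\in C_c(G)$ and $\sigma\in G$ let
\[
M_n^f(\sigma)=(P_{t_n/2}f)\Big(\sigma\,\phi\Big(\frac{t_0-t_n}{2}\Big)\Big),\qquad0\le n\le N .
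\]
This is the martingale of \cite{AppBan} that closes on $f(\sigma\phi(t_0/2))$, observed at finitely many times. Right invariance of Haar measure and the symmetry of $P_t$ give
\begin{equation}\label{norms}
\int_G\E|M_N^f|^pd\sigma\le\|f\|_p^p,\qquad
\int_G\E(M_n^fM_n^g)\,d\sigma=\langle P_{t_n}f,g\rangle .
\end{equation}
Put $Q_0=P_{t_0}$ and $Q_n=P_{t_n}-P_{t_{n-1}}$ for $n\ge1$. By orthogonality, the differences $D_n^f$ of $M^f$ satisfy
\begin{equation}\label{diffs}
\int_G\E(D_n^fM_N^g)\,d\sigma=\int_G\E(D_n^fD_n^g)\,d\sigma=\langle Q_nf,g\rangle .
\end{equation}

Let $f,g\in C_c(G)$ and let $L$ be a positive integer. For each $\sigma$ define two sequence-valued martingales by
\[
f_n(j)=\mathbf 1_{\{|j|\le L\}}M_n^{U^jf}(\sigma),\qquad
g_n(j)=\mathbf 1_{\{|j|\le L\}}M_n^{U^jg}(\sigma),
\]
and let $d_n$ be the differences of the first. Consider
\[
\Lambda_L=\int_G\E\sum_{j\in\Z}\sum_{n=0}^N(K_{ct_n}d_n)(j)\,g_N(j)\,d\sigma .
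\]
H\"older's inequality, Theorem \ref{mart} and \eqref{norms} give
\[
|\Lambda_L|\le(2L+1)B_p\|f\|_p\|g\|_q .
\]
On the other hand $U$ commutes with $Q_n$, so $\langle Q_nU^{j+k}f,U^jg\rangle=\langle U^kQ_nf,g\rangle$. By \eqref{diffs},
\[
\Lambda_L=\sum_{n=0}^N\sum_{|k|\le2L}(2L+1-|k|)\,b_{ct_n}(k)\,\langle U^kQ_nf,g\rangle .
\]
Dividing by $2L+1$ and letting $L\to\infty$, we obtain
\begin{equation}\label{discrete}
\Big|\Big\langle\sum_{n=0}^NK^y_{t_n}Q_nf,g\Big\rangle\Big|\le B_p\|f\|_p\|g\|_q .
\end{equation}

Summation by parts gives
\[
\sum_{n=0}^NK^y_{t_n}Q_n=K^y_{t_N}P_{t_N}+\sum_{n=0}^{N-1}(K^y_{t_n}-K^y_{t_{n+1}})P_{t_n}.
\]
The right side is the integral in \eqref{subord}, with $t=t_0$ and with $P_u$ replaced by a step function. Since $u\mapsto P_uf$ is continuous in $L^2(G)$, it converges strongly to that integral as the mesh of the partition $0<t_N<\dots<t_0$ tends to zero. Letting $t_0\to\infty$, we conclude from \eqref{subord} and \eqref{discrete} that $|\langle R_yf,g\rangle|\le B_p\|f\|_p\|g\|_q$. This is our main result.

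\begin{theorem}\label{riesz}
Let $G$ be a Lie group, $y\in G$ and $c>0$. Let $\calL_0$ be the generator of a L\'evy process satisfying \eqref{hyp}, and let $\calL=\calL_0+c\Delta_y$. Then $R_y=\sqrt c\,\nabla_y(-\calL)^{-1/2}$ extends to $L^p(G)$ for all $1<p<\infty$, and
\[
\|R_yf\|_p\le\cot\Big(\frac{\pi}{2p^*}\Big)\|f\|_p .
\]
\end{theorem}

Corollary \ref{lattice} below shows that the constant is best possible here, and hence also in Theorem \ref{mart} and in \eqref{matsaev}.

\section{Lattices, compact groups and $\R^n$: Fourier multipliers}

\subsection{The simple random walk on $\Z^d$}
Take $G=\Z^d$, $y=e_j$, $c=1$ and $\calL_0=\sum_{k\ne j}\Delta_{e_k}$. Then $\calL$ is the discrete Laplacian, and $R_j=R_{e_j}$ has symbol
\[
m(x)=\frac{e^{ix_j}-1}{\big(\sum_{k=1}^d|e^{ix_k}-1|^2\big)^{1/2}} .
\]
These are the transforms of \cite{Lus,DIPV}. They differ from the operators obtained by sampling the Euclidean Riesz kernels.

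Regard $m$ as a periodic multiplier on $\R^d$. It has the same norm there, because it acts separately on each coset of $\Z^d$. Dilations preserve multiplier norms, and $m(\varepsilon x)\to ix_j/|x|$ boundedly as $\varepsilon\downarrow0$. So the norm of $R_j$ is at least that of the Euclidean Riesz transform, which is $B_p$ by \cite{IwaMar}. When $d=1$ we have $m(x)=ie^{ix/2}$ on $(0,2\pi)$, and this is the symbol of $-T_{1/2}$. Combining this with Theorem \ref{riesz}, we obtain the following.

\begin{corollary}\label{lattice}
For all $1\le j\le d$ and $1<p<\infty$,
\[
\|R_j\|_{\ell^p(\Z^d)\to\ell^p(\Z^d)}=\cot\Big(\frac{\pi}{2p^*}\Big).
\]
In particular, the Riesz--Titchmarsh transform $T_{1/2}$ has the same norm on $\ell^p(\Z)$ as the Hilbert transform has on $L^p(\R)$.
\end{corollary}

\subsection{Central processes on compact groups}
Let $G$ be compact and let $\phi$ be symmetric with conjugation invariant laws. Examples are Brownian motion for a bi-invariant metric and the processes subordinate to it. Then \eqref{hyp} holds for every $y\in G$. For each irreducible representation $\pi$ there is an $\alpha_\pi\le0$ with $\E\,\pi(\phi(t))=e^{t\alpha_\pi}I$; see \cite[\S4]{AppBan}. With $\widehat f(\pi)=\int_Gf(\sigma)\pi(\sigma^{-1})d\sigma$ we have $\widehat{Uf}(\pi)=\pi(y)\widehat f(\pi)$ and $\widehat{P_tf}(\pi)=e^{t\alpha_\pi}\widehat f(\pi)$. Theorem \ref{riesz} then takes the following form.

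\begin{corollary}
For every $y\in G$ and $c>0$, the matrices
\[
m(\pi)=\sqrt c\,(\pi(y)-I)\big\{c(2I-\pi(y)-\pi(y)^*)-\alpha_\pi I\big\}^{-1/2},
\]
taken to be zero on the kernel of the matrix in braces, form a Fourier multiplier of norm at most $B_p$ on $L^p(G)$.
\end{corollary}

\subsection{Symmetric processes on $\R^n$}
Let $a$ be a non-negative definite matrix and let $\nu$ be a symmetric L\'evy measure on $\R^n$ with an atom at $y$. Removing the atoms at $\pm y$ leaves the characteristics of a symmetric L\'evy process. Theorem \ref{riesz} with $c=\nu(\{y\})$ shows that
\[
m(\xi)=\frac{\sqrt{\nu(\{y\})}\,(e^{i\xi\cdot y}-1)}
{\big(a\xi\cdot\xi+\int_{\R^n}(1-\cos\xi\cdot x)\,\nu(dx)\big)^{1/2}}
\]
is a multiplier of norm at most $B_p$ on $L^p(\R^n)$, where $0/0=0$. These are first order counterparts of the multipliers of \cite{BanBog,BanBieBog}.

\subsection{Non-symmetric laws}
A different random order gives a bound for laws with no symmetry, such as the one-time laws of an arbitrary L\'evy process. The Gaussian sign formula in the proof is classical in communication theory.

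\begin{theorem}
Let $\varphi$ be the characteristic function of any probability measure on $\R^n$. Then
\[
m=\frac{\Im\varphi}{\sqrt{1-(\Re\varphi)^2}},
\]
with $0/0=0$, is a multiplier of norm at most $B_p$ on $L^p(\R^n)$.
\end{theorem}

\begin{proof}
For $0<r<1$ let $m^{(r)}$ be defined like $m$, with $r\varphi$ in place of $\varphi$. Then $|m^{(r)}|\le1$. Multiplier bounds pass to bounded pointwise limits, so it suffices to treat $m^{(r)}$ for a measure carried by a lattice $\varepsilon\Z^n$. By dilating and working on cosets, we may work on $\ell^p(\Z^n)$. The binomial series shows that $m^{(r)}$ has a summable kernel.

Given distinct characters $\xi_j$, put $\rho_{jk}=r\varphi(\xi_j-\xi_k)+(1-r)\delta_{jk}$. This matrix is positive definite with unit diagonal. Let $(W_j)$ be a circularly symmetric complex Gaussian vector with $\E(W_j\overline{W_k})=\rho_{jk}$, and let $\alpha_j=\arg W_j$.

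For $j\ne k$, diagonalizing the Hermitian form $\Im(W_j\overline{W_k})$ shows that it has the law of $\lambda_+E_1+\lambda_-E_2$. Here $E_1,E_2$ are independent standard exponential variables, $\lambda_+>0>\lambda_-$, and
\[
\lambda_++\lambda_-=\Im\rho_{jk},\qquad\lambda_+\lambda_-=-\tfrac14(1-|\rho_{jk}|^2).
\]
Consequently
\[
\E\sgn\sin(\alpha_j-\alpha_k)=\frac{\lambda_++\lambda_-}{\lambda_+-\lambda_-}
=\frac{\Im\rho_{jk}}{\sqrt{1-(\Re\rho_{jk})^2}}=m^{(r)}(\xi_j-\xi_k).
\]
For $j=k$ the two outer expressions vanish. Now apply Proposition \ref{criterion}.
\end{proof}

\section{The integers, revisited}

Theorem \ref{transfer} contains more than \eqref{matsaev}, and in one dimension we can use all of it. In this section $\widehat f(\xi)=\int_\R f(x)e^{-2\pi ix\xi}dx$. The Paley--Wiener space $PW^p$ consists of the $f\in L^p(\R)$ whose Fourier transform is supported in $[-\frac12,\frac12]$. Put
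\[
N_f(\theta)=\sum_{n\in\Z}|f(n+\theta/\pi)|^p .
\]
Plancherel and P\'olya \cite{PlaPol} showed that $N_f(\theta)$ is comparable with $\|f\|_p^p$, uniformly in $\theta$ and $f$. We show that the condition
\begin{equation}\label{condC}
\int N_f(\theta)\,\kappa(d\theta)\ge0\qquad\text{for all }f\in PW^p
\end{equation}
follows from \eqref{condB} and implies \eqref{condA}.

Assume \eqref{condB}. By density we may suppose that $\widehat f\in C_c^\infty(-\frac12,\frac12)$. We may also suppose that $f$ is real, since $|f|^p$ is a constant multiple of the average of $|\Re(e^{is}f)|^p$ over $s$. For even $L$ let
\[
f^L(x)=\sum_{k\in\Z}f(x+kL),\qquad c_k=\frac1L\widehat f\Big(\frac kL-\frac12\Big),\qquad Q(z)=\sum_{k=1}^{L-1}c_kz^k .
\]
Then $c_{L-k}=\overline{c_k}$, and Poisson summation gives
\begin{equation}\label{poisson}
Q(e^{2\pi ix/L})=e^{i\pi x}f^L(x).
\end{equation}
Let $S$ be the nilpotent shift on $\C^L$, and let $T=2Q(S)$, which is nilpotent. The matrix $W=S+e^{2i\theta}(S^*)^{L-1}$ is unitary, with eigenvalues $e^{2\pi i(n+\theta/\pi)/L}$ for $n\in\Z_L$. It satisfies $W^k=S^k+e^{2i\theta}(S^*)^{L-k}$ for $1\le k<L$. Hence
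\[
T_\theta=e^{-i\theta}\sum_{k=1}^{L-1}c_k\big(S^k+e^{2i\theta}(S^*)^{L-k}\big)=e^{-i\theta}Q(W).
\]
By \eqref{poisson},
\[
\|T_\theta\|_p^p=\sum_{-L/2\le n<L/2}|f^L(n+\theta/\pi)|^p .
\]
As $L\to\infty$ this tends to $N_f(\theta)$ uniformly in $\theta$, and \eqref{condC} follows.

Next assume \eqref{condC}, and let $F\in\mathcal P_0$. Choose $\varepsilon>0$ with $\varepsilon\deg F<2\pi$ and $\varepsilon/\pi$ irrational, and choose $g$ with $\widehat g\in C_c^\infty(\R)$ and $\|g\|_p=1$. For small $\delta>0$ the function
\[
f(x)=\delta^{1/p}g(\delta x)\,\Re\big(e^{-i\pi x}F(e^{i\varepsilon x})\big)
\]
belongs to $PW^p$. At $x=n+\theta/\pi$ its last factor has modulus $|F_\theta(e^{i\varepsilon x})|$. The points $e^{i\varepsilon n}$ are equidistributed on $\T$, so $N_f(\theta)\to\|F_\theta\|_p^p$ boundedly as $\delta\to0$. This gives \eqref{condA}. Together with Theorem \ref{transfer}, we have proved the following.

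\begin{theorem}\label{equiv}
For $1<p<\infty$ and any finite real signed measure $\kappa$ on $[0,\pi]$, conditions \eqref{condA}, \eqref{condB} and \eqref{condC} are equivalent.
\end{theorem}

By the sampling theorem of \cite{PlaPol}, the formula
\[
f(x)=\frac{\sin\pi x}{\pi}\sum_{m\in\Z}\frac{a(m)}{x-m}
\]
defines an isomorphism of $\ell^p(\Z)$ onto $PW^p$. By \eqref{Talpha} we have $N_f(0)=\|a\|_p^p$ and $N_f(\pi\alpha)=\|T_\alpha a\|_p^p$. Apply Theorem \ref{equiv} to $\kappa=C^p\delta_0-\delta_{\pi\alpha}$. It shows that $\|T_\alpha\|\le C$ exactly when \eqref{hkv} holds with constant $C$ at $\theta=\pi\alpha$. This proves Laeng's conjecture.

\begin{corollary}\label{laeng}
For $0<\alpha<1$ and $1<p<\infty$,
\[
\|T_\alpha\|_{\ell^p(\Z)\to\ell^p(\Z)}=B_p(\pi\alpha)=\|\cos(\pi\alpha)I+\sin(\pi\alpha)H\|_{L^p(\R)\to L^p(\R)} .
\]
\end{corollary}

Our last result concerns the sampling inequalities themselves. Lubinsky \cite{Lub} showed that the best constants for $PW^p$ agree with the best degree-independent constants for polynomials. We can now give their values.

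\begin{corollary}\label{sampling}
Let $1<p<\infty$ and $A_p=\big(\frac1\pi\int_0^\pi|\cos\theta|^pd\theta\big)^{1/p}$. For every $f\in PW^p$,
\begin{equation}\label{PP}
\frac{\sin(\pi/2p^*)}{A_p}\,\|f\|_p\le\Big(\sum_{n\in\Z}|f(n)|^p\Big)^{1/p}\le\frac{\cos(\pi/2p^*)}{A_p}\,\|f\|_p .
\end{equation}
For every polynomial $Q$ of degree less than $L$,
\begin{equation}\label{MZ}
\frac{\sin(\pi/2p^*)}{A_p}\,\|Q\|_p\le\Big(\frac1L\sum_{n=1}^L|Q(e^{2\pi in/L})|^p\Big)^{1/p}\le\frac{\cos(\pi/2p^*)}{A_p}\,\|Q\|_p .
\end{equation}
Both constants in \eqref{PP} are best possible, and those in \eqref{MZ} are the best that do not depend on $L$.
\end{corollary}

\begin{proof}
We have
\[
\frac1\pi\int_0^\pi N_f(\theta)\,d\theta=\|f\|_p^p,\qquad\frac1\pi\int_0^\pi\|F_\theta\|_p^p\,d\theta=A_p^p\|F\|_p^p .
\]
Apply Theorem \ref{equiv} to linear combinations of $\delta_0$ and Lebesgue measure. It turns \eqref{verb}, together with its sharpness, into \eqref{PP} and its sharpness.

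To obtain \eqref{MZ}, take $g$ as above, apply \eqref{PP} to
\[
f(x)=\delta^{1/p}g(\delta x)\,e^{-i\pi(L-1)x/L}\,Q(e^{2\pi ix/L}),
\]
and let $\delta\to0$. Conversely, suppose that \eqref{MZ} holds for all $L$ with some pair of constants. Identity \eqref{poisson} is valid for every complex $f$ with $\widehat f\in C_c^\infty(-\frac12,\frac12)$. Applying \eqref{MZ} to that polynomial and letting $L\to\infty$ gives \eqref{PP} with the same pair of constants.
\end{proof}

\end{document}
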